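# Integral Fourier coefficients of quaternionic modular forms on SO(4,n), U(2,m) and G₂

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that cuspidal quaternionic modular forms on $\mathrm{SO}(4,n)$, $n\ge7$, of any weight and any principal congruence level, have a basis with Fourier coefficients in $\mathbf Z$. Every coefficient is a universal integral combination of finitely many of them. We deduce that cuspidal quaternionic forms of any congruence level have a basis with cyclotomic integer coefficients on $\mathrm U(2,m)$ in weight $\ell>\max(2m,7)$, and on $G_2$ and $\mathrm{SO}(4,m)$, $3\le m\le6$, in weight $\ell\ge8$.

## 1. Introduction

Quaternionic modular forms [GW, GGS] are not holomorphic, but they have scalar Fourier coefficients [W2, P1, HMY]. The basic question is whether these coefficients are arithmetic. The best previous results known to us are the following.

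- On $\mathrm U(2,m)$, Hilado, McGlade and Yan [HMY] proved algebraicity for certain theta lifts from $\mathrm U(1,1)$. Kim and Shan [KS] proved rationality, with bounded denominators, for certain Eisenstein series.
- On $G_2$, Pollack [P3] proved that cusp forms of even weight $\ell\ge6$ have a basis with cyclotomic coefficients.
- On the rank four groups $F_4,E_6,E_7,E_8$, Pollack [P4] proved that cusp forms have a basis with coefficients in $\overline{\mathbf Q}$. That theorem does not bound denominators.
- The groups $\mathrm{SO}(4,n)$ are explicitly left open in [P4]. Algebraicity was known for special forms, such as theta lifts from $\mathrm{Sp}_4$ [P2].

Write $S_\ell(\Gamma)$ for the space of cuspidal quaternionic forms of weight $\ell$ and level $\Gamma$. Below, orthogonal and unitary groups are attached to arbitrary quadratic spaces over $\mathbf Q$, or Hermitian spaces over imaginary quadratic fields, of the stated signature.

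**Theorem 1.** *Let $H$ and $\ell$ be as in the table, and let $\Gamma\subset H(\mathbf Q)\cap H(\mathbf R)^0$ be a congruence subgroup.*

| $H$ | weight |
|---|---|
| $\mathrm{SO}(4,n)$, $n\ge7$ | $\ell\ge1$ |
| $\mathrm U(2,m)$, $m\ge1$ | $\ell>\max(2m,7)$ |
| $\mathrm{SO}(4,m)$, $3\le m\le6$, or split $G_2$ | $\ell\ge8$ |

*(a) $S_\ell(\Gamma)$ has a basis whose Fourier coefficients all lie in one ring $\mathbf Z[\zeta_M]$.*

*(b) Every element of $S_\ell(\Gamma)$ is a linear combination of cusp forms of congruence level with Fourier coefficients in $\mathbf Z$.*

*(c) Every simultaneous eigenspace of a commuting family of semisimple Hecke operators on $S_\ell(\Gamma)$ has a basis whose coefficients are integers of a number field.*

For $n\ge7$ we prove more. The principal congruence subgroups $\Gamma(M)$ and the discriminant $D(T)$ of a Fourier index $T$ are defined in §2.

**Theorem 2.** *Let $n\ge7$, $\ell\ge1$ and $M\ge1$. On $\mathrm{SO}(4,n)$ the following hold.*

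*(a) Fourier expansion identifies $S_\ell(\Gamma(M))$ with the space of formal cusp forms of Definition 4.1.*

*(b) $S_\ell(\Gamma(M))$ has a basis of forms $\varphi$ with $a_\varphi(T)\in\mathbf Z$ and $a_{\varphi|\gamma}(T)\in\mathbf Z[\zeta_M]$ for all $T$ and all $\gamma\in\Gamma(1)$.*

*(c) There is $D_0$ such that each functional $\varphi\mapsto a_\varphi(T)$ on $S_\ell(\Gamma(M))$ is a $\mathbf Z$-linear combination of those with $D(T)\le D_0$.*

Part (c) is a Sturm bound modulo every ideal. For the full cuspidal spaces on the orthogonal and unitary groups, and on $G_2$ in odd weight, even algebraicity is new. We do not treat weights below the stated ranges, or integrality on $F_4$ and $E_n$.

**Method.** We follow the plan of [P4], which goes back to [IPY, BR]: characterize Fourier expansions by linear relations, and show that formal solutions converge. There are three new steps.

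1. We prove an uncertainty principle for modular forms for Weil representations, valid at every place of $\overline{\mathbf Q}$ (§5). Together with a lattice point count, it bounds the coefficients at all places (§6).
2. We prove a converse theorem for orthogonal groups, using isotropic three-spaces (§7).
3. We show that every cusp form on the smaller groups is a restriction from $\mathrm{SO}(4,n)$ (§8).

The holomorphy and modularity of the Fourier–Jacobi coefficients in §§3–4 are essentially due to [J+, P4, Mc]. We derive them in a form that can be reversed.

## 2. Quaternionic forms on SO(4,n)

Put $\mathbf e(x)=e^{2\pi ix}$. Let $V$ be a rational quadratic space of signature $(4,n)$, $n\ge7$, and write $v^2=(v,v)$. By Meyer's theorem, $V$ contains a lattice
$$L=\bigoplus_{i=1}^4(\mathbf Ze_i+\mathbf Zf_i)\oplus L_4,$$
where the $e_i,f_i$ are hyperbolic pairs and $L_4$ is a negative definite maximal even lattice. Let $L_j$ be the complement of the first $j$ planes, $L_j^*$ its dual, and $V_j=L_j\otimes\mathbf Q$.

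Put $G=\mathrm{SO}(V_{\mathbf R})^0$ and $\Gamma(1)=G\cap \mathrm O(L)$. Let $\Gamma(M)$ be the kernel of the action of $\Gamma(1)$ on $L/ML$. Implied constants may depend on $L,M,\ell$.

For isotropic $e$ and $u\in e^\perp$, put
$$E(e,u)v=v+(v,e)u-(v,u)e-\tfrac12u^2(v,e)e.$$
These maps form a group $N_e\cong e^\perp/e$. Eichler's criterion [GHS, Prop. 3.3] shows that the integral ones generate groups acting transitively on the primitive isotropic vectors of each of the maximal lattices $L,L_1,L_2$. Hence $\Gamma(1)$ is transitive on bases of primitive isotropic sublattices of any given rank at most $3$.

### Quaternionic sections

Let $\mathcal D$ be the space of positive four-planes $z\subset V_{\mathbf R}$, continuously oriented. Fix $z_0\in\mathcal D$, with stabilizer $K$ and majorant norm $\|\cdot\|$. Write $[v_1,\dots,v_j]$ for the volume spanned by the projections of the $v_i$ to $z$.

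The isotropic planes $\langle w_1,w_2\rangle\subset z_{\mathbf C}$ with $w_1\wedge w_2$ self-dual form a conic $C_z$. The powers $(w_1\wedge w_2)^\ell$ span the fibre at $z$ of a homogeneous bundle. The group acts on its sections by $(\varphi|g)(z)=g^{-1}\varphi(gz)$.

Under one normal subgroup $\mathrm{SU}(2)$ of $K$, the fibre at $z_0$ is $\mathbb V=\mathrm{Sym}^{2\ell}\mathbf C^2$, and the complexified tangent space is $\mathfrak p=\mathbf C^2\otimes\mathfrak w$. A section is *quaternionic* if its covariant derivative lies in the first summand of
$$\mathbb V\otimes\mathfrak p=(\mathrm{Sym}^{2\ell+1}\otimes\mathfrak w)\oplus(\mathrm{Sym}^{2\ell-1}\otimes\mathfrak w).$$
This is Schmid's equation. It is elliptic, so $L^2_{\rm loc}$ convergence of solutions implies smooth convergence to a solution.

A *cusp form* is a $\Gamma$-invariant quaternionic section of moderate growth with vanishing constant terms. These definitions, and the next lemma, apply to all groups in Theorem 1.

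**Lemma 2.1.** *Let $\mathcal M$ be the quotient of $U(\mathfrak g)\otimes_{U(\mathfrak k)}\mathbb V$ by the submodule generated by $\mathrm{Sym}^{2\ell-1}\otimes\mathfrak w\subset\mathfrak p\otimes\mathbb V$. Then $\mathcal M$ has an infinitesimal character. It has at most one nonzero unitary quotient, and such a quotient is irreducible.*

*Proof.* The dual of the $j$-th graded piece of $\mathcal M$ consists of tensors in $\mathfrak p^{\otimes j}\otimes\mathbb V$ in which each of the $j$ factors $\mathbf C^2$ is symmetric with the $2\ell$ factors of $\mathbb V$. So it lies in $\mathrm{Sym}^{2\ell+j}\otimes\mathfrak w^{\otimes j}$. Thus $\mathcal M$ is admissible and is generated by a $K$-type of multiplicity one. The assertions follow. ∎

A quaternionic section generates a quotient of $\mathcal M$. Hence cusp forms are cuspidal automorphic forms in the usual sense. They decay rapidly, and $S_\ell(\Gamma)$ is finite-dimensional.

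### Whittaker functions

Let $P$ be the stabilizer of $U=\langle e_1,e_2\rangle$, and let $P_0$ be the Levi factor that also stabilizes $\langle f_1,f_2\rangle$. Put $\nu(p)=\det(p|_U)$. The unipotent radical $N$ of $P$ has centre $Z=E(e_1,\mathbf Re_2)$.

For $T\in\mathrm{Hom}(U,U^\perp)_{\mathbf R}$, write $T=(y,y')=(Te_1,Te_2)$ and $D(T)=y^2y'^2-(y,y')^2$. Call $T$ *positive* if $y,y'$ have positive definite Gram matrix and $(e_1,y,e_2,y')$ projects to an oriented basis of $z$. This does not depend on $z$.

All but two planes in $C_z$ have a basis with $(w_i,e_j)=\delta_{ij}$. Identify the set of these planes with $\mathbf C^\times$, with coordinate $\xi$. For positive $T$ define
$$W_T(z)=\frac1{[e_1,e_2]}\int\mathbf e\big((w_1,y)+(w_2,y')\big)\,(w_1\wedge w_2)^\ell\,\frac{d\xi}\xi,\tag{2.1}$$
along a ray from $0$ to $\infty$ on which the exponential decays.

To see that such rays exist, change the basis of $U_{\mathbf R}$ so that $e_1,e_2$ project to the first two vectors of an oriented orthonormal basis $u_1,\dots,u_4$ of $z$. With $\xi=e^{i\theta}$,
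$$w_1=u_1+i(u_3\cos\theta+u_4\sin\theta),\qquad w_2=u_2+i(u_3\sin\theta-u_4\cos\theta).\tag{2.2}$$
Put $y_j=(y,u_j)$, $y_j'=(y',u_j)$ and $\alpha=(y+iy',u_3+iu_4)$. The exponential in (2.1) is
$$\mathbf e(y_1+y_2')\exp\big(-\pi(\bar\alpha\xi+\alpha/\xi)\big).$$
Positivity gives $y_3y_4'-y_4y_3'<0$, so
$$|\alpha|^2\ge y_3^2+y_4^2+y_3'^2+y_4'^2.\tag{2.3}$$
For $y,y'\in V_2\otimes\mathbf R$, this gives $|\alpha|\gg\|T\|$ locally uniformly in $z$. The components of $W_T$ are multiples of the familiar functions $(\alpha/|\alpha|)^jK_j(2\pi|\alpha|)$, $|j|\le\ell$.

Directly from (2.1),
$$W_T|p=\nu(p)^\ell|\nu(p)|\,W_{p^{-1}Tp},\qquad W_{T+s}=\mathbf e(\operatorname{tr}s)W_T\tag{2.4}$$
for $p\in P$ and $s\in\mathrm{End}(U_{\mathbf R})$.

The usual Penrose transform argument shows that $W_T$ is quaternionic. Write the self-dual null vectors at $z_0$ as $x^2$, with $x\in\mathbf C^2$. Then
$$g^{-1}W_T(gz_0)=\int h(gx^2)\,x^{2\ell}\,\langle x,dx\rangle,$$
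where $h$ is holomorphic and homogeneous of degree $-\ell-1$. Differentiate in the direction $a\otimes w\in\mathfrak p$. The ends of the contour contribute nothing, by exponential decay. The derivative of $h$ is linear in $a$, and it vanishes for $a=x$ because $x\otimes w$ annihilates $x^2$. So the covariant derivative is an integral of elements of $x^{2\ell+1}\otimes\mathfrak w$.

We use the following theorem of Pollack [P1], extending [W2]; see also [P4, §3]. For $\mathrm U(2,m)$ it is due to [HMY].

> For a nontrivial unitary character of the Heisenberg unipotent radical, the quaternionic sections of moderate growth that transform by it form a space of dimension at most one. Only positive definite characters occur in a cusp form.

The positive definite characters form one orbit of the identity component of the real Levi factor. For $G$ they correspond to our positive $T$. The standard Whittaker functions transform under this connected group by $\nu^{\ell+1}$, as in (2.4). They therefore agree with ours up to one constant independent of $T$, which does not affect the theorems.

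Thus the constant term along $Z$ of $\varphi\in S_\ell(\Gamma(M))$ is
$$\varphi_Z=\sum_{T\in\mathcal T}a_\varphi(T)W_T,\qquad\mathcal T=\{T\text{ positive}:\ y,y'\in M^{-1}L_2^*\}.$$
Boundedness of $\varphi$ and (2.4) give $a_\varphi(T)\ll_\varphi D(T)^{(\ell+1)/2}$. The family $a^\gamma=a_{\varphi|\gamma}$, indexed by $\gamma\in\Gamma(M)\backslash\Gamma(1)$, satisfies:

**(P)** If $p\in P\cap\Gamma(1)$ and $p^{-1}Tp=T'+s$, with $T,T'\in\mathcal T$ and $s\in\mathrm{End}(U)$, then
$$a^{\gamma p}(T')=\nu(p)^\ell\,\mathbf e(\operatorname{tr}s)\,a^\gamma(T).$$

## 3. Expansion along an isotropic line

Let $v\in e_1^\perp$ with $v^2>0$. Exactly one plane in $C_z$ has a basis with
$$(w_1,e_1)=1,\qquad (w_2,e_1)=(w_2,v)=0,\qquad\operatorname{Im}(w_1,v)>0.$$
Indeed, the first two conditions leave two conjugate planes. We have $\operatorname{Im}(w_1,v)=[e_1,v]/[e_1]^2$.

Modulo $e_1$, the vector $w_2$ lies in one component $\Omega_v$ of the cone
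$$\{w\in V_1\otimes\mathbf C:\ w^2=(w,v)=0,\ (w,\bar w)>0\}.$$
For $f$ homogeneous of degree $-\ell$ on $\Omega_v$, put
$$\Phi_v[f](z)=[e_1,v]^{-1}\,\mathbf e\big((w_1,v)\big)\,f(w_2)\,(w_1\wedge w_2)^\ell.$$
Under $E(e_1,u)$ this section is multiplied by $\mathbf e((u,v))$. Also put $f_{y'}(w)=(w,e_2)^{-\ell}\,\mathbf e\big((w,y')/(w,e_2)\big)$.

**Lemma 3.1.** *For positive $T$, $\ W_T=\int_{\mathbf R}\Phi_{y+ce_2}[f_{y'}]\,dc$.*

*Proof.* Both sides are multiplied by $\mathbf e(\operatorname{tr}s)$ under $T\mapsto T+s$. Both are multiplied by $(a_1a_2)^{-\ell-1}$ if the basis of $U_{\mathbf R}$ is replaced by $(a_1e_1,\,a_2e_2+a_3e_1)$ with $a_1,a_2>0$.

So we may assume (2.2), with $y,y'\perp u_1,u_2$, $y_4=0$ and $y_3=r>0$. Then $y_4'<0$ and $\operatorname{Re}\alpha>0$, so we may integrate (2.1) over $\theta=i\vartheta$, $\vartheta\in\mathbf R$. On this contour,
$$(w_2,y)=-r\sinh\vartheta,\qquad(w_1,y)=ir\cosh\vartheta.$$
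Hence $\langle w_1,w_2\rangle$ is the plane attached to $y+ce_2$ for $c=r\sinh\vartheta$. Finally, $dc/[e_1,y+ce_2]=d\vartheta$. ∎

The same calculation gives $\operatorname{Im}(w_2,y')>0$ when $(w_2,e_2)=1$.

Call a family $a^\gamma:\mathcal T\to\mathbf C$ *tame* if $|a^\gamma(T)|\le\exp O(\log^2(2+D(T)))$. For a tame family satisfying (P), the series
$$\psi^\gamma=\sum_Ta^\gamma(T)W_T$$
converges locally uniformly by (2.3), and $\psi^{\gamma p}=\psi^\gamma|p$ for $p\in P\cap\Gamma(1)$.

Expand $\psi^\gamma$ along $N_{e_1}$. Its coefficient at $v\in M^{-1}L_1^*$ vanishes unless $v=y+ce_2$ with $y\in V_2$ and $y^2>0$. Since $W_T|E(e_1,sf_2)=W_{(y,\,y'-sy)}$, unfolding and Fourier inversion in Lemma 3.1 show that this coefficient is
$$\psi_v^\gamma=\Phi_v[f_v^\gamma],\qquad f_v^\gamma=\frac1M\sum_{y'\bmod My}a^\gamma(y,y')f_{y'}.\tag{3.1}$$

**Lemma 3.2.** *For $z=gz_0$ and $R=2+\|g\|+\|v\|$,*
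$$|\psi_v^\gamma(z)|\le\exp\big(O(\log^2R)-2\pi[e_1,v]/[e_1]^2\big).$$

*Proof.* Normalize $(w_2,e_2)=1$ and put $\varrho=[e_1,v,e_2]/[e_1,v]$. Then
$$|w_1\wedge w_2|=\frac2{[e_1]\varrho},\qquad\operatorname{Im}(w_2,y')=\frac{[e_1,v,e_2,y']}{\varrho\,[e_1,v,e_2]}.$$
The vectors $e_1,v,e_2,y'$ are independent elements of a fixed lattice, and they span a positive semidefinite space. On such a space, projection to $z$ shrinks the majorant norm of $z$ by a factor of at most $\sqrt2$. So each bracket is within a factor $R^{O(1)}$ of the corresponding Euclidean volume.

If $y'$ is shortest in its class modulo $My$, it follows that $\operatorname{Im}(w_2,y')\ge R^{-O(1)}\|y'\|$. Now sum (3.1), using tameness. ∎

## 4. Formal cusp forms

Say that $T$ has *type* $B=(b,Y)$ if
$$y=Y+ce_3,\qquad y'=bf_3+Y'+de_3,\qquad b>0,\quad Y,Y'\in V_3,\quad Y^2>0.$$
Put $\mu=(c,Y')\in\mathbf Q\oplus V_3$. Write $Y'=\lambda+rY$ with $\lambda\perp Y$, and set
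$$\rho=r+\frac{bc}{2Y^2},\qquad q(\mu)=c\rho-\frac{\lambda^2}{2b},\qquad t=d-q(\mu).$$
Then
$$D(T)=2bY^2\,t.\tag{4.1}$$
Such a $T$ is positive exactly when $t>0$ and $Y$ lies in a fixed component $\mathcal C$ of $\{Y^2>0\}$.

In the coordinates $(c,\rho,\lambda)$, the form $q$ is the sum of a hyperbolic plane and a positive definite space of dimension $n-3$. Let $\langle\ ,\ \rangle$ be its bilinear form, so that $\langle\mu,\mu\rangle=2q(\mu)$.

For $T\in\mathcal T$, the vector $\mu$ ranges over $\mathcal L=M^{-1}(\mathbf Z\oplus L_3^*)$. The vector $((x,Y),\,jY-bx)$ pairs with $\mu$ to give $jc+(x,Y')$. Hence
$$\mathcal L^*=\{((x,Y),\,jY-bx):\ j\in M\mathbf Z,\ x\in ML_3\}.$$
On $\mathcal L^*$ the form $q$ equals $j(x,Y)-bx^2/2$, which is an integer. So $A=\mathcal L/\mathcal L^*$ is a discriminant form, and
$$|A|\asymp b^{\,n-3}\,Y^2.\tag{4.2}$$

Translation of $\mu$ by $\mathcal L^*$, with $t$ fixed, is effected by $y'\mapsto y'+jy$ and by $E(e_3,-x)$. Both come from $P_0\cap\Gamma(M)$. So for a family satisfying (P) we may write $a^\gamma(T)=c^\gamma(\mu,t)$ with $\mu\in A$. Put
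$$F_B^\gamma(\tau;\mu)=\sum_{t>0}c^\gamma(\mu,t)\,\mathbf e(t\tau),\qquad k=\ell-\frac{n-3}2.$$

Embed $\mathrm{SL}_2(\mathbf Z)$ in $\Gamma(1)$ by its standard action on the basis $(f_3,f_2)$ and the dual action on $(e_3,e_2)$. Its upper triangular subgroup lies in $P$. For $h=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, (P) gives
$$F_B^{\gamma h}(\tau;\mu)=\mathbf e(q(\mu))F_B^\gamma(\tau+1;\mu).$$
Let $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

**Definition 4.1.** A *formal cusp form* is a family satisfying (P) such that every $F_B^\gamma$ converges on the upper half-plane and
$$F_B^{\gamma S}(\tau;\mu)=\tau^{-k}\,\frac{\mathbf e(-\frac{n-3}8)}{|A|^{1/2}}\sum_{\mu'\in A}\mathbf e(-\langle\mu,\mu'\rangle)\,F_B^\gamma(-1/\tau;\mu').\tag{Q}$$

In other words, the $F_B^\gamma$ form a cusp form of weight $k$ for a Weil representation.

**Proposition 4.2.** *For a tame family satisfying (P), condition (Q) is equivalent to*
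$$(\psi^{\gamma h})_v=(\psi^\gamma|h)_v\tag{4.3}$$
*for all $\gamma$, all $h\in\mathrm{SL}_2(\mathbf Z)$, and all $v=Y+c_2e_2+c_3e_3$ with $Y\in\mathcal C$.*

*Proof.* By (P), it suffices to treat $h=S$. Then (4.3) reads $f_v^{\gamma S}(w)=f_{Sv}^\gamma(Sw)$.

Write $w=f_2+\tau f_3+x+\eta_2e_2+\eta_3e_3\in\Omega_v$, with $x\in V_3\otimes\mathbf C$. Since $\operatorname{Im}(w,y')>0$ as $d\to\infty$, we have $\operatorname{Im}\tau>0$ on this open set. Let $x_0$ be the component of $x$ orthogonal to $Y$, and put
$$\kappa=c_2+c_3\tau=-(x,Y),\qquad\eta=\eta_3+\frac{c_3\kappa}{2Y^2}.$$
Then $(\tau,x_0,\eta)$ are coordinates. For $T$ of type $B$ with $c=c_3$,
$$(w,y')=b\eta-c_2\rho+(x_0,\lambda)+\tau\big(t-\lambda^2/2b\big).$$
Thus (3.1) becomes
$$f_v^\gamma(w)=\sum_{b>0}\mathbf e(b\eta)\sum_\lambda\widetilde F_B^\gamma(\tau;c_3,c_2,\lambda)\,\mathbf e\Big((x_0,\lambda)-\frac{\tau\lambda^2}{2b}\Big),$$
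where
$$\widetilde F(\tau;c_3,c_2,\lambda)=\frac1M\sum_{\rho\bmod M}F(\tau;c_3,\rho,\lambda)\,\mathbf e(-c_2\rho).$$

The element $S$ sends $(c_3,c_2)$ to $(-c_2,c_3)$. Using $w^2=0$ and $x^2=x_0^2+\kappa^2/Y^2$, we find that $Sw/\tau$ has coordinates
$$\big(-1/\tau,\ x_0/\tau,\ \eta+x_0^2/2\tau\big).$$
Apply Poisson summation in $\lambda$ to $f_{Sv}^\gamma(Sw)$. It produces the factor $(\tau/i)^{(n-3)/2}\mathbf e(-bx_0^2/2\tau)$, whose exponential cancels the change in $\eta$.

Comparing coefficients, (4.3) says that $\widetilde F_B^{\gamma S}(\tau;c_3,c_2,\cdot)$ is $\tau^{-k}\mathbf e(-\frac{n-3}8)$ times the Fourier transform in $\lambda$ of $\widetilde F_B^\gamma(-1/\tau;-c_2,c_3,\cdot)$. Fourier transforms of periodic lattice functions are taken with their self-dual normalization.

Now undo the transform in $\rho$. The substitution $(c_3,c_2)\mapsto(-c_2,c_3)$ becomes the Fourier transform of the hyperbolic plane, with kernel $\mathbf e(-c\rho'-c'\rho)$. The result is exactly (Q). ∎

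For the coefficients of a cusp form $\varphi$, both sides of (4.3) equal $(\varphi|\gamma h)_v$. So cusp forms give formal cusp forms.

## 5. An uncertainty principle at every place

Fix a formal cusp form and a type $B$. We first pass to holomorphic Jacobi forms.

The discriminant form $A$ has at most $n-1$ generators and signature $n-3$ modulo $8$. By Nikulin's existence theorem [Ni, Cor. 1.10.2], it is the discriminant form of a positive definite even lattice $(\Lambda,q)$ of rank $n+5$. Put
$$J^\gamma(\tau,\mathfrak z)=\sum_{\lambda\in\Lambda^*}F_B^\gamma(\tau;\lambda)\,\mathbf e\big(\tau q(\lambda)+\langle\lambda,\mathfrak z\rangle\big).$$
By the theta transformation formula, (Q) is equivalent to
$$J^{\gamma h}=J^\gamma|h\qquad(h\in\mathrm{SL}_2(\mathbf Z)),\tag{5.1}$$
for the Jacobi action of weight $\ell+4$ and index $\Lambda$.

Each $F_B^\gamma(\cdot\,;\mu)$ is a modular form of congruence level. It is therefore a finite combination of such forms with integer coefficients (see [SS] for half-integral weight).

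The next proposition says that the first few coefficients control all the others, even after a set of components is discarded.

**Proposition 5.1.** *There are constants $C,\delta>0$, depending only on $L,M,\ell$, with the following properties. Let $\mathcal E\subset A$ satisfy $|\mathcal E|\le\delta|A|^{1/2}$.*

*(a) For all $\gamma,\mu,t$,*
$$|c^\gamma(\mu,t)|\ll|A|^{1/2}(1+t)^{|k|}\max_{\gamma',\ \mu'\notin\mathcal E,\ t'\le C}|c^{\gamma'}(\mu',t')|.$$

*(b) If $c^\gamma$ takes algebraic values, then for every nonarchimedean place $\mathfrak l$ of $\overline{\mathbf Q}$,*
$$|c^\gamma(\mu,t)|_{\mathfrak l}\le\max_{\mu'\notin\mathcal E,\ t'\le C}|c^\gamma(\mu',t')|_{\mathfrak l}.$$

*Proof of (a).* Regard $F=(F_B^\gamma(\cdot\,;\mu))_{\gamma,\mu}$ as one vector, with the Euclidean norm. Then $(\operatorname{Im}\tau)^{k/2}\|F(\tau)\|$ is invariant under $\mathrm{SL}_2(\mathbf Z)$.

Let $\mathfrak m$ be the maximum of $\|F\|$ on $\operatorname{Im}\tau\ge\frac12$. By the maximum principle, it is attained at some $\tau_1$ with $\operatorname{Im}\tau_1=\frac12$ and $|\operatorname{Re}\tau_1|\le\frac12$. Note that $\operatorname{Im}(-1/\tau_1)\ge1$.

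Invariance and Parseval's formula give
$$\sum_{\gamma,\mu,t}|c^\gamma(\mu,t)|^2e^{-4\pi ts}\le s^{-2|k|}\mathfrak m^2\qquad(0<s\le\tfrac12).$$
In particular $|c^\gamma(\mu,t)|\ll(1+t)^{|k|}\mathfrak m$.

For each $\mu$, the exponents $t$ lie in a progression of step $1/M$. Take $s=\frac14$ and apply Cauchy–Schwarz. For $C=C(\varepsilon)$ large, the terms with $t>C$ contribute at most $\varepsilon\mathfrak m$ to $\|F\|$ on $\operatorname{Im}\tau\ge\frac12$.

Let $\mathrm{pr}$ be the projection onto the coordinates $\mu\in\mathcal E$, and let $\mathfrak r$ be the maximum in (a). On $\operatorname{Im}\tau\ge\frac12$,
$$\|(1-\mathrm{pr})F\|\le\varepsilon\mathfrak m+O(|A|^{1/2}\mathfrak r).$$
By (Q), $F(\tau_1)=\tau_1^{-k}\,\mathcal UF(-1/\tau_1)$ with $\mathcal U$ unitary. The Fourier matrix has entries of modulus $|A|^{-1/2}$, so $\|\mathrm{pr}\,\mathcal U\,\mathrm{pr}\|\le\delta$. Hence
$$\mathfrak m\le(1+2^{|k|})\big(\varepsilon\mathfrak m+O(|A|^{1/2}\mathfrak r)\big)+2^{|k|}\delta\,\mathfrak m.$$
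For small $\varepsilon$ and $\delta$, this gives $\mathfrak m\ll|A|^{1/2}\mathfrak r$.

*Proof of (b).* We specialize to torsion points, as in [RR], and average an order function, as in [GSZ]. Drop $\gamma$ from the notation, and assume $c\ne0$. The coefficients lie in a fractional ideal of a number field, so we may scale to get $\max|c(\mu,t)|_{\mathfrak l}=1$. Define a continuous function on $\Lambda_{\mathbf R}/\Lambda$ by
$$o(x)=\min\{t+q(\lambda+x):\ \lambda\in\Lambda^*,\ |c(\lambda,t)|_{\mathfrak l}=1\}.$$
We claim that its mean is at most $\kappa_0=(\ell+4)M^3/12$.

For a nonzero modular form $g$ with algebraic coefficients, let $\operatorname{ord}g$ be the least exponent whose coefficient has maximal $\mathfrak l$-adic size. This is additive in products, by Gauss's lemma. Sturm's theorem [St] gives $\operatorname{ord}g\le jM^3/12$ for $g$ of weight $j$ and principal level $M$. It holds for every $\mathfrak l$, including those dividing $M$.

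Let $p$ be a large prime not lying below $\mathfrak l$. For $x,x'\in p^{-1}\Lambda$, put
$$\begin{aligned}J_{x,x'}(\tau)&=\mathbf e\big(\tau q(x)+\tfrac12\langle x,x'\rangle\big)J(\tau,x\tau+x')\\&=\mathbf e(\tfrac12\langle x,x'\rangle)\sum_{\lambda,t}c(\lambda,t)\,\mathbf e(\langle\lambda,x'\rangle)\,\mathbf e\big(\tau(t+q(\lambda+x))\big).\end{aligned}$$
The powers $J_{x,x'}^{2p}$ depend only on $x,x'$ modulo $\Lambda$. By (5.1), the principal congruence subgroup of level $M$ permutes them. Apply Sturm's theorem to the product of the nonzero ones. We find that the average of $\operatorname{ord}J_{x,x'}$ is at most $\kappa_0$, where the zero function is assigned order $0$. All these orders are nonnegative.

Fix $x$ in a bounded fundamental domain. Up to a root of unity, the coefficient of $J_{x,x'}$ at the exponent $o(x)$ is a Laurent polynomial in $n+5$ variables, which range independently over the $p$-th roots of unity as $x'$ varies. This polynomial is nonzero modulo $\mathfrak l$, and its degree is bounded independently of $p$ and $x$. So its value is a unit for a proportion $1-O_J(1/p)$ of the $x'$. For these $x'$ we have $\operatorname{ord}J_{x,x'}=o(x)$. Letting $p\to\infty$ proves the claim.

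The torus $\Lambda_{\mathbf R}/\Lambda$ has volume $|A|^{1/2}$, and $o\le2\kappa_0$ on at least half of it. That part is covered by the balls $q(x+\lambda)\le2\kappa_0$, one for each class $\lambda\in A$ having a unit coefficient with $t\le2\kappa_0$. Hence there are $\gg|A|^{1/2}$ such classes, with a constant independent of $B$ and $\mathfrak l$. For small $\delta$, one of them lies outside $\mathcal E$. ∎

### Galois conjugation

Let $\sigma\in\mathrm{Aut}(\mathbf C)$, with $\sigma(\zeta_M)=\zeta_M^u$. Let $d_\sigma$ act on $L/ML$ by $u$ on $e_1,e_2$, by $u^{-1}$ on $f_1,f_2$, and trivially on $L_2$. It lies in $\Gamma(M)\backslash\Gamma(1)$, since it lifts to the $\mathrm{SL}_2(\mathbf Z)$ generated by $E(e_1,e_2)$ and $E(f_1,f_2)$.

**Proposition 5.2.** *If $a$ is a formal cusp form, so is $(\sigma a)^\gamma(T)=\sigma\big(a^{d_\sigma^{-1}\gamma d_\sigma}(T)\big)$.*

*Proof.* The element $d_\sigma$ commutes with $P_0\cap\Gamma(1)$ and normalizes the image of $Z\cap\Gamma(1)$. Also $d_\sigma^{-1}E(e_i,v)d_\sigma\equiv E(e_i,u^{-1}v)$ for $i=1,2$ and $v\in L_2$. This gives (P).

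The conjugates of the $F_B^\gamma$ converge, because these are combinations of modular forms with integer coefficients.

For (Q), let $E_2$ be the normalized Eisenstein series of weight two. Expand $\exp\big(-E_2(\tau)q(2\pi i\mathfrak z)/12\big)J^\gamma$ in powers of $2\pi i\mathfrak z$, using a basis of $\Lambda$, and call the Taylor coefficients $g_j^\gamma(\tau)$ (compare [EZ, §3]). Their Fourier coefficients are finite rational combinations of the $c^\gamma(\mu,t)$. By the transformation law of $E_2$, (5.1) is equivalent to $g_j^{\gamma h}=g_j^\gamma|h$, in weight $\ell+4+|j|$.

For a modular form $g$ of level $M$, Shimura's reciprocity law (see [BN]) states that
$$(g|h_1)^\sigma=g^\sigma|h\quad\text{if}\quad h_1\equiv\mathrm{diag}(1,u)\,h\,\mathrm{diag}(1,u)^{-1}\pmod M.$$
This $h_1$ is congruent to $d_\sigma^{-1}hd_\sigma$. So the conjugate family satisfies (5.1). ∎

## 6. Descent on the discriminant

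**Theorem 6.1.** *There is $D_0=D_0(L,M,\ell)$ such that every formal cusp form has the following properties.*

*(a) It is tame.*

*(b) If $a^\gamma$ takes algebraic values, then for every nonarchimedean place $\mathfrak l$,*
$$\sup_T|a^\gamma(T)|_{\mathfrak l}=\max_{D(T)\le D_0}|a^\gamma(T)|_{\mathfrak l}.$$

We start with Cassels' bound for small zeros, in the form given by Birch and Davenport [BD]. Isotropic vectors are understood to be nonzero.

**Lemma 6.2.** *Let $\Lambda$ be an even lattice of bounded rank, possibly degenerate, with a Euclidean norm satisfying $|(v,v')|\le|v||v'|$. If $\Lambda$ has an isotropic vector, it has one of length $\ll1+\operatorname{vol}\Lambda$.*

*Proof.* Let $u$ be a shortest isotropic vector, and suppose that $|u|$ exceeds a large multiple of $1+\operatorname{vol}\Lambda$. Apply Minkowski's theorem to the Euclidean projection of $\Lambda$ along $u$. It gives $v=su+\epsilon\in\Lambda$, independent of $u$, with $|s|\le\frac12$ and $|\epsilon|\le\frac12$. In particular $|v|<|u|$.

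The lattice vector
$$\tfrac12v^2\,u-(u,v)v=\tfrac12\epsilon^2\,u-(u,\epsilon)\epsilon$$
has square zero and is shorter than $u$, so it vanishes. Then $v^2=0$, a contradiction. ∎

For $T=(y,y')\in\mathcal T$, let $|\cdot|$ be the majorant norm on $V_2\otimes\mathbf R$ attached to the positive plane $\Pi=\langle y,y'\rangle$. The lattice $\Lambda_y=L_2\cap y^\perp$ has signature $(1,n-2)$ and volume $|\det\Lambda_y|^{1/2}\ll|y|$. By Meyer's theorem and Lemma 6.2, it contains an isotropic vector of length $\ll|y|$. The next lemma describes when this bound is sharp.

**Lemma 6.3.** *Suppose that $|y|\ll R$, that all isotropic vectors of $\Lambda_y$ have length $\gg R$, and that $R$ is large. Then $\operatorname{vol}\Lambda_y\asymp R$. Moreover, $\Lambda_y$ contains $n-2$ independent vectors of length $O(1)$ spanning a negative definite space.*

*Proof.* By Lemma 6.2, every sublattice containing an isotropic vector has volume $\gg R$. This gives the first assertion.

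Let $v_1,\dots,v_{n-1}$ realize the successive minima $m_1\le\dots\le m_{n-1}$. Then $\prod m_i\ll R$. Also $m_1\ge1$, by integrality and the hypothesis.

Approximating a suitable multiple of a unit vector in $\Pi\cap y^\perp$, we find $v\in\Lambda_y$ with $v^2>0$ and $|v|\ll m_{n-1}$. Consider the lattice generated by $v_1,\dots,v_4,v$, replacing $v$ by $v_5$ if these vectors are dependent. It has rank five and is not definite, so it contains an isotropic vector. Hence
$$R\ll m_1m_2m_3m_4\,m_{n-1},$$
and therefore $m_5\cdots m_{n-2}\ll1$. Since $n\ge7$, this gives $m_{n-2}\ll1$.

The lattice generated by $v_1,\dots,v_{n-2}$ has bounded volume, so it is anisotropic. By Meyer's theorem it is definite, necessarily negative. ∎

A *flag* for $T$ consists of a basis $(e,e')$ of $U\cap L$ and a primitive isotropic $u\in L_2$ with $(Te,u)=0$. Its *size* is $2|(Te',u)|\,(Te)^2$.

After changing signs of $e'$ and $u$ if necessary, an element of $P_0\cap\Gamma(1)$ moves the flag to $(e_1,e_2,e_3)$. It moves $T$ to an index of some type $(b,Y)$, where $2bY^2$ is the size. By (P), this changes the coefficient only by a sign.

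Choose $e$ so that $Te$ is shortest, and choose $|u|\ll|Te|$. The component of $Te'$ orthogonal to $Te$ has length $D(T)^{1/2}/|Te|$. So every $T$ has a flag with
$$Y^2\ll D(T)^{1/2},\qquad b\ll D(T)^{1/2}.\tag{6.1}$$
By (4.1) and Proposition 5.1, this controls $a^\gamma(T)$ by coefficients of discriminant $O(D(T))$. That just fails to be a descent, and the exceptional set $\mathcal E$ will close the gap.

Let $X=R^4$ be large. Call $T$ *good* if it has a flag of size at most $X/2C$, where $C$ is the constant of Proposition 5.1. Otherwise call it *bad*.

**Lemma 6.4.** *Suppose $b\asymp Y^2\asymp R^2$. The bad $T$ of type $(b,Y)$ with $t\le C$ occupy $O_\varepsilon(R^{n-3+\varepsilon})$ classes $\mu\in A$.*

*Proof.* For such $T$, (4.1), (6.1) and badness give $D(T)\asymp R^4$. After adding an integer multiple of $y$ to $y'$, we have $|y|\asymp|y'|\asymp R$. Also
$$|e_3|^2=2b^2Y^2/D(T)\ll R^2.$$

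A primitive isotropic $u$ orthogonal to $y$ or to $y'$ gives a flag of size $\ll R^3|u|$. So badness forces $|u|\gg R$. Apply Lemma 6.3 to $y$ and to $y'$. The orthogonal complements of the two negative definite spaces are rational positive planes $\Pi_0\ni y$ and $\Pi_1\ni y'$.

The short vectors spanning $\Pi_0^\perp$ have a bounded, integral, nondegenerate Gram matrix. This has two consequences. First, $\Pi_0$ lies in one of finitely many $\mathrm O(L_2)$-orbits. Second, $|v|^2\ll-v^2$ on $\Pi_0^\perp$, so $\Pi$ is at bounded distance from $\Pi_0$.

Apply an element of $\mathrm O(L_2)$ that moves $\Pi_0$ into a fixed finite set. Then $|\cdot|$ is comparable to a fixed norm, so $\Pi_1$ also lies in a fixed finite set. Let $u$ be the image of $e_3$. We count the resulting triples $(y,u,y')$.

- The vector $y\in\Pi_0$ has prescribed square. The divisor bound leaves $O(R^\varepsilon)$ choices.
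- We have $u\in\Lambda_y$ and $|u|\ll R$. Since $\operatorname{vol}\Lambda_y\asymp R$ while $L_2\cap\Pi_0^\perp$ has bounded volume, there are $O(1)$ choices for the component of $u$ in $\Pi_0$. Its other component lies in a fixed definite lattice of rank $n-2$ and has prescribed square $O(R^2)$. This leaves $O(R^{n-4+\varepsilon})$ choices.
- The vector $y'\in\Pi_1$ has length $O(R)$ and lies on the line $(y',u)=b$. This leaves $O(R)$ choices.

It remains to see that each triple comes from $O(1)$ classes $\mu$. Two indices giving the same triple differ by some $y'\mapsto y'+jy$ and by an isometry $E(e_3,x)g_0$, where $x\in L_3$ and $g_0\in\mathrm O(L_3)$ fixes $Y$. The stabilizer of $Y$ is a finite subgroup of $\mathrm{GL}_{n-2}(\mathbf Z)$, so it has bounded order. Finally, $j$ and $x$ matter only modulo $M$. ∎

*Proof of Theorem 6.1.* Let $m(X)$ be the largest absolute value of a coefficient with $D(T)\le X$. In the archimedean case we use all $\gamma$. In the $\mathfrak l$-adic case we use the given $\gamma$ and its right translates by $P\cap\Gamma(1)$, which by (P) give the same maximum. The maximum exists because these $T$ form finitely many orbits under $P_0\cap\Gamma(M)$.

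Suppose $T$ is good and $D(T)\ll X$. Apply Proposition 5.1 with $\mathcal E=\emptyset$ to a flag of size at most $X/2C$. By (4.1) and (4.2), the coefficient of $T$ is at most $X^{O(1)}m(X/2)$ in the archimedean case. It is at most $m(X/2)$ in the $\mathfrak l$-adic case.

Suppose $T$ is bad and $D(T)\le X$. Then the flag (6.1) has $b\asymp Y^2\asymp R^2$, so $|A|^{1/2}\asymp R^{n-2}$. For large $X$, the classes in Lemma 6.4 form an admissible set $\mathcal E$. Proposition 5.1 now bounds the coefficient of $T$ by coefficients of good indices of discriminant $O(X)$.

Thus, for all $X$ beyond a bound $D_0$ independent of $\mathfrak l$,
$$m(X)\le X^{O(1)}m(X/2)\ \text{ at the archimedean place},\qquad m(X)\le m(X/2)\ \text{ at }\mathfrak l.$$
Iteration proves both statements. ∎

## 7. The converse theorem and the proof of Theorem 2

**Proposition 7.1.** *Every formal cusp form comes from a unique element of $S_\ell(\Gamma(M))$.*

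*Proof.* By Theorem 6.1, the sections $\psi^\gamma$ are defined. For a rational isotropic plane $U'=\gamma U$, put $\varphi^{U'}=\psi^\gamma|\gamma^{-1}$. This is well defined by (P), and it is invariant under $Z_{U'}=\gamma Z\gamma^{-1}$. The assignment $U'\mapsto\varphi^{U'}$ is $\Gamma(M)$-equivariant, and so are the constructions below.

*Step 1: coefficients along a line.* Let $e$ be primitive isotropic, and let $v\in e^\perp/e$ be rational with $v^2>0$. For a rational isotropic plane $U'\ni e$ orthogonal to $v$, take the $v$-th coefficient of $\varphi^{U'}$ along $N_e$. We claim that it does not depend on $U'$.

Suppose first that two such planes span an isotropic three-space. Choose $\gamma\in\Gamma(1)$ with $\gamma e_1=e$ such that the planes are $\gamma U$ and $\gamma hU$, with $h\in\mathrm{SL}_2(\mathbf Z)$. Then $\gamma^{-1}v=Y+c_2e_2+c_3e_3$. We may assume $Y\in\mathcal C$, because the map acting by $-1$ on the third and fourth hyperbolic planes lies in $\Gamma(1)$. The two coefficients now agree by (4.3).

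In general, $v^\perp\subset e^\perp/e$ has Witt index two, by Meyer's theorem. So it has isotropic lines, and any two of them are joined by a chain of consecutively orthogonal isotropic lines. This proves the claim. Call the common coefficient $\varphi_{e,v}$.

*Step 2: convergence.* Put $\varphi^e=\sum_{v^2>0}\varphi_{e,v}$. After translating by $\Gamma(1)$, take $e=e_1$ and $v\in M^{-1}L_1^*$. Some $h\in\mathrm{SL}_2(\mathbf Z)$ with $\|h\|\ll\|v\|$ makes $h^{-1}v$ orthogonal to $e_2$. So the bound of Lemma 3.2 holds for every $\varphi_{e_1,v}$.

At $z=gz_0$, the ratio $[e_1,v]/[e_1]$ is the least length of the projection of a vector $v+se_1$, $s\in\mathbf R$. Since $v^2\gg1$,
$$[e_1,v]/[e_1]\gg\max\big(1,\|v\|/\|g\|\big).$$
Hence $\varphi^{e}$ converges locally uniformly to a quaternionic section. Where $[e_1]\ll\|g\|^{-1}$, we get $[e_1,v]/[e_1]^2\gg\max(\|g\|,\|v\|)$. So $\varphi^{e_1}$ is bounded on such regions.

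By construction, for every rational isotropic plane $U'\ni e$,
$$\text{the constant term of }\varphi^e\text{ along }Z_{U'}\text{ is }\varphi^{U'}.\tag{7.1}$$

*Step 3: independence of $e$.* Let $e,e'$ be orthogonal isotropic vectors, and choose a rational isotropic three-space $U_3$ containing both. Expand $\varphi^e$ and $\varphi^{e'}$ along the abelian unipotent group $\exp(\wedge^2U_3)$.

A character $\chi$ in these expansions is a rational alternating form on $U_3$. Since the dimension is odd, its radical contains a primitive vector $e_0$. If $e$ and $e_0$ are independent, then $\chi$ is trivial on $Z_{\langle e,e_0\rangle}$. So by (7.1), $\varphi^e$ and $\varphi^{e_0}$ have the same $\chi$-coefficient. This also holds if $e=\pm e_0$.

The same argument applies to $e'$. Hence $\varphi^e$ and $\varphi^{e'}$ have the same $\chi$-coefficient for every $\chi$, and they are equal. Joining isotropic lines by chains, we see that $\varphi=\varphi^e$ is independent of $e$. It is therefore $\Gamma(M)$-invariant.

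*Step 4: cuspidality.* By reduction theory and transitivity on isotropic lines, every point of $\mathcal D$ is $\Gamma(1)$-equivalent to some $gz_0$ with $[e_1]\ll\|g\|^{-1}$. Step 2, applied to each $\varphi|\gamma$, shows that $\varphi$ is bounded.

The unipotent radical of the stabilizer of an isotropic subspace $U'\ni e$ contains $E(e,U'^\perp)$. No character $v$ with $v^2>0$ is trivial on this group. So $\varphi$ is cuspidal. By (7.1), it has the prescribed coefficients.

Finally, every rational character of $N_e$ is trivial on some $Z_{U'}$. So a form is determined by its constant terms along the groups $Z_{U'}$, which gives uniqueness. ∎

*Proof of Theorem 2.* Part (a) follows from Propositions 4.2 and 7.1.

Proposition 5.2 now gives a semilinear action of $\mathrm{Aut}(\mathbf C)$ on the finite-dimensional space $S_\ell(\Gamma(M))$. The subgroup fixing $\zeta_M$ acts coordinatewise on the $a^\gamma(T)$. So a basis dual to a set of these coordinates has all its coefficients in $\mathbf Q(\zeta_M)$.

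By Hilbert's Theorem 90 for $\mathbf Q(\zeta_M)/\mathbf Q$, there is a basis fixed by every $\sigma$. Its coefficients $a^1(T)$ are rational. Multiply it by an integer so that the finitely many values $a^\gamma(T)$ with $D(T)\le D_0$ become integral. By Theorem 6.1(b), all coefficients are then integral. This proves (b).

For (c), let $\mathcal S$ be the rational span of this basis. The functionals with $D(T)\le D_0$ generate a finitely generated subgroup $\mathcal R\subset\mathcal S^\vee$. By Theorem 6.1(b), each $a(T)$ is integral on every vector of $\mathcal S$ on which $\mathcal R$ is integral. By duality, $a(T)\in\mathcal R$. ∎

## 8. Restriction and the proof of Theorem 1

Let $H$ be in the second or third row of the table. It acts on a rational quadratic space with four positive directions: the trace form of the Hermitian space, the defining space, or the trace zero octonions with the appropriate sign. Add a negative definite space to obtain $V$, with $n=\max(2m,7)$ in the unitary case and $n=7$ otherwise. In all cases $\ell>n$. We also write $H$ for $H(\mathbf R)^0\subset G$.

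The cocharacter defining the Heisenberg parabolic of $H$ and its rational Levi factor has weights $1,0,-1$ on $V$. The outer weight spaces are isotropic planes. Choose $L$ so that the three weight spaces are $U$, $V_2$ and $\langle f_1,f_2\rangle$. Then this parabolic is $H\cap P$, its unipotent radical is $N_H=H\cap N$, and $Z$ is the centre of $N_H$.

Choose $z_0$ from a Cartan involution of $H$ that inverts the cocharacter. For a suitable orientation, the distinguished $\mathrm{SU}(2)$ of $H$ is the distinguished $\mathrm{SU}(2)$ of $G$. Thus $\mathfrak p_H=\mathbf C^2\otimes\mathfrak w_H$ with $\mathfrak w_H\subset\mathfrak w$, and quaternionic sections restrict to quaternionic sections.

The restriction of a cusp form is a rapidly decreasing automorphic form, by Lemma 2.1. It is therefore a cusp form.

**Lemma 8.1.** *Up to one nonzero constant, the Fourier coefficient of $\varphi|_H$ at a character $\chi$ of $N_H$ is the sum of the $a_\varphi(T)$ over those $T$ that restrict to $\chi$. This sum is finite.*

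*Proof.* The vector $(u_1+iu_2)\wedge(u_3+iu_4)$ lies in $\mathfrak{su}(2)_{\mathbf C}\subset\mathfrak h_{\mathbf C}$. Its component of weight one therefore lies in $\mathrm{Lie}(N_H)_{\mathbf C}$. Up to a fixed factor, the number $\alpha$ at $z_0$ is the value of $T$ on this component. So $\alpha$ depends only on $\chi$, and (2.3) gives finiteness.

It follows that $W_T(z_0)$, which is nonzero, depends only on $\chi$. By (2.4) and the Iwasawa decomposition of $H$, so does $W_T|_H$. By multiplicity one, $W_T|_H$ is a nonzero multiple of the standard Whittaker function of $\chi$. The multiple is constant on the orbit of positive definite characters, because both functions transform by $\nu^{\ell+1}$ under the connected Levi factor. ∎

The next argument is in the spirit of Burger–Li–Sarnak [BLS] and Bergeron [Be].

**Proposition 8.2.** *If $\ell>n$, every cusp form $f$ of weight $\ell$ and congruence level on $H$ is the restriction of a cusp form of congruence level on $G$.*

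*Proof.* We may assume that $f\neq0$ has level $\Gamma_H=H\cap\Gamma(M)$, with $M\ge3$.

*Step 1: a spectral gap.* Use the standard coordinates for weights of $K=\mathrm{SO}(4)\times\mathrm{SO}(n)$, so that
$$\rho_c=(1,0;\tfrac n2-1,\tfrac n2-2,\dots),\qquad\rho_{nc}=(\tfrac n2,\tfrac n2;0,\dots).$$
Let $\pi_\ell$ be the discrete series with lowest $K$-type $\mathbb V$. Its Harish-Chandra parameter is $\lambda_\ell=(\ell,\ell;0,\dots)-\rho_{nc}+\rho_c$. Let $\Omega$ be the Casimir operator, and put $\Delta=\Omega(\pi_\ell)-\Omega$.

The $K$-type $\mathrm{Sym}^{2\ell-1}\otimes\mathfrak w$ has highest weight $\mu=(\ell,\ell-1;1,0,\dots)$, and $\mu-\rho_{nc}$ is dominant. If an irreducible unitary representation $\pi$ contains this $K$-type, then Parthasarathy's Dirac inequality [VZ, Lemma 4.2] gives
$$\Delta(\pi)\ge\|\lambda_\ell\|^2-\|\mu-\rho_{nc}+\rho_c\|^2=2(\ell-n)\ge2.$$
So $\pi_\ell$ does not contain it, and $\pi_\ell$ is a quotient of $\mathcal M$. By Lemma 2.1, any irreducible unitary $\pi$ that contains $\mathbb V$ but not this $K$-type is $\pi_\ell$.

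Now decompose $L^2(\Gamma'\backslash G)$ as a direct integral, for any discrete $\Gamma'\subset G$. We conclude that on $L^2$ sections, $\Delta$ has spectrum in $\{0\}\cup[2,\infty)$, and that its kernel consists of quaternionic sections generating $\pi_\ell$. For arithmetic $\Gamma'$ these are cusp forms, because a tempered representation in the discrete spectrum is cuspidal [W1, Thm. 4.3].

*Step 2: an $L^2$ extension of $f$ to $\Gamma_H\backslash G$.* Let $\pi_H\subset\pi_\ell$ be the closed $H$-span of $\mathbb V$, and let $\mathrm{pr}$ be the orthogonal projection onto it. The vectors of $\mathbb V$ are analytic and satisfy the quaternionic relation for $H$. So by Lemma 2.1, $\pi_H$ is irreducible and isomorphic to the representation generated by $f$. It is square-integrable, since it embeds in $L^2(G)|_H$, which is a multiple of $L^2(H)$.

Let $\iota:\pi_H\to L^2(\Gamma_H\backslash H)$ be the intertwiner that sends $v\in\mathbb V$ to $\langle f,v\rangle$. Define $F$ by
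$$\langle F(g),v\rangle=\iota\big(\mathrm{pr}\,\pi_\ell(g)v\big)(1).$$
The functional $\iota(\mathrm{pr}\,\cdot)(1)$ is continuous on smooth vectors. So $F$ is a $\Gamma_H$-invariant quaternionic section, and $F|_H=f$. Fix a nonzero $v_0\in\mathbb V$. Schur orthogonality on $H$ gives
$$\int_{\Gamma_H\backslash G}|\langle F,v\rangle|^2\ll\int_{H\backslash G}\|\mathrm{pr}\,\pi_\ell(g)v\|^2dg\ll\int_G|\langle\pi_\ell(g)v,v_0\rangle|^2dg<\infty.$$

*Step 3: approximation.* The operator $\Delta$ is essentially self-adjoint on the complete manifold $\Gamma_H\backslash\mathcal D$, and $\Delta F=0$. So there are compactly supported smooth sections $F_\varepsilon$ with
$$\|F-F_\varepsilon\|_2+\|\Delta F_\varepsilon\|_2<\varepsilon.$$

The congruence groups $\Gamma_j=\Gamma_H\Gamma(j!)$, $j\ge M$, decrease to $\Gamma_H$, because the algebraic group $H$ is Zariski closed. So any given compact subset of $\Gamma_H\backslash\mathcal D$ embeds in $\Gamma_j\backslash\mathcal D$ for large $j$.

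Transplant $F_\varepsilon$ to $\Gamma_j\backslash\mathcal D$ and project it to $\ker\Delta$. By Step 1, we obtain a cusp form within $\varepsilon/2$ of $F_\varepsilon$. Letting $\varepsilon\to0$ and $j\to\infty$, we get $\Gamma_H$-invariant cusp forms on $G$ that converge to $F$ in $L^2_{\rm loc}$, hence pointwise.

Their restrictions lie in $S_\ell(\Gamma_H)$ and converge pointwise to $f$. Restrictions form a subspace of this finite-dimensional space, so $f$ is itself a restriction. ∎

*Proof of Theorem 1.* Part (b) follows from Theorem 2(b), Lemma 8.1 and Proposition 8.2. In the first row of the table, only Theorem 2 is needed.

Call a form *cyclotomic* if each of its rational translates has coefficients in $\frac1{M'}\mathbf Z[\zeta_{M'}]$, for some $M'$ depending on the translate. Every rational element of $G$ is a product $\gamma p$, with $\gamma\in\Gamma(1)$ and $p\in P$ rational. So by (2.4), the basis forms of Theorem 2(b) are cyclotomic. By Lemma 8.1, so are their restrictions to $H$, after removing the constant.

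These forms span the cusp forms of all congruence levels. Averaging over $\Gamma$ preserves the cyclotomic property. Hence $S_\ell(\Gamma)$ has a cyclotomic basis, and scaling it proves (a).

For (c), let $\mathcal N\subset S_\ell(\Gamma)$ consist of the forms whose rational translates all have zero coefficients. Coefficients of translates separate the elements of $S_\ell(\Gamma)/\mathcal N$. So the $\overline{\mathbf Q}$-span of the cyclotomic forms is a $\overline{\mathbf Q}$-structure on this quotient. Hecke operators are finite sums of rational translates, so they preserve it.

By semisimplicity, a simultaneous eigenspace in $S_\ell(\Gamma)$ maps onto the corresponding eigenspace of the quotient, and the latter is defined over $\overline{\mathbf Q}$. So the eigenspace has a basis of forms which, modulo $\mathcal N$, are finite algebraic combinations of cyclotomic forms. Clearing denominators proves (c). ∎
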